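\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\title{Topology of Theta Divisors and Gonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The theta divisor of a compact Riemann surface is studied as a topological space. We prove that two curves with homeomorphic theta divisors have the same gonality and, for every $d$, Brill--Noether loci $W^1_d$ of the same dimension. No assumption of genericity is made. The proof gives an explicit cohomology class attached to the theta divisor which is non-zero exactly when the curve has a pencil of degree $d$.
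\end{abstract}

\section{Introduction}
Let $C$ be a compact Riemann surface of genus $g\geq 2$, $J$ its Jacobian and $\Theta$ the theta divisor. The meromorphic functions on $J$ that are holomorphic off $\Theta$ form a module $A$ over the ring $\mathcal D$ of translation invariant differential operators. The de Rham complex of $A$ computes $H^*(J-\Theta,\mathbb C)$, so the generators and relations of $A$ are constrained by the topology of $\Theta$. For a non-singular theta divisor Cho and Nakayashiki \cite{CN} found a free resolution of $A$ whose shape depends on $g$ alone. The theta divisor of a curve of genus $g\geq4$ is singular, and its topology changes with the curve. One is led to ask which properties of $C$ this topology records.

By Torelli's theorem the complex structure of $(J,\Theta)$ records everything. In contrast, only finitely many topological types of $\Theta$ occur in each genus, by generic topological triviality \cite{V}. We prove that the topological space $\Theta$ still determines the gonality of $C$, that is, the least degree of a non-constant meromorphic function on $C$. More generally it determines, for every $d$, the dimension of the variety $W^1_d$ of line bundles of degree $d$ with at least two independent sections. This holds for all curves (Theorem \ref{main}).

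The lowest gonalities are visible in classical results. For $g\geq4$ the singular locus of $\Theta$ has dimension $g-3$ if $C$ is hyperelliptic and $g-4$ otherwise \cite{ACGH}. Teixidor \cite{T} determined when it is reducible; for $g\geq6$ this requires $C$ to be trigonal or bielliptic. These tests do not separate gonalities larger than four, since the singular locus is then always irreducible of dimension $g-4$.

The closest earlier work on the topology is that of Bressler and Brylinski \cite{BB}. They computed the intersection cohomology of $\Theta$, which has the same Betti numbers for all non-hyperelliptic curves, and studied the action of $L\mapsto K_C\otimes L^{-1}$ on it. Nakayashiki \cite{N} determined $H^*(\Theta)$ and $H^*(J-\Theta)$ for hyperelliptic curves. For generic curves the local structure of $\Theta$ is described in \cite{B}. To our knowledge no topological characterization of higher gonality was known.

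We find the pencils in the tensor square of the intersection complex of $\Theta$. Its cohomology is that of the space of pairs of linearly equivalent effective divisors of degree $g-1$. Adding and removing a common point of the two divisors defines an action of $sl_2$, which carries the information of degree $d$ to degree $g-1$ without loss. Operators of this kind are well known. They appear in \cite{Nj} for Hilbert schemes, in \cite{FK} for quasi-maps from $\PP^1$ and in \cite{MN} for Quot schemes on curves. The same cohomology is a stalk of one of the convolutions studied by Weissauer \cite{W}. The second step is a rigidity statement. Although a homeomorphism is not assumed to lift to the symmetric product, it preserves the powers of the tautological class, up to a sign and the involution above.

We do not construct a free resolution of $A$ for every Jacobian. We also do not know whether the topology of $J-\Theta$ alone determines the gonality, and we make no claim on $W^r_d$ for $r\geq2$.

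The paper is arranged as follows. In section 2 the loci $W^1_d$ are related to fiber products of symmetric products. The action of $sl_2$ is constructed in section 3, and the criterion for the existence of pencils is derived in section 4. Sections 5 and 6 concern the effect of a homeomorphism on intersection cohomology. The main theorem is proved in section 7. Curves of genus three, five and seven are discussed in section 8. The proofs of two lemmas on special divisors are given in the appendices.

\section{Symmetric products}
From now on cohomology has rational coefficients unless others are indicated. Fix a point $o\in C$ and identify $\operatorname{Pic}^d(C)$ with $J$ by $L\mapsto L(-d\,o)$. Let $C_d$ be the $d$-th symmetric product, $u_d:C_d\to J$ the Abel map and $W_d$ its image. Thus $\Theta=W_{g-1}$. We set
\[
W^r_d=\{L\in\operatorname{Pic}^d(C)\mid h^0(L)\geq r+1\}\subset J .
\]
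A negative upper bound for a dimension means that the set is empty.

We use the following classical results (\cite{ACGH}, Chapters IV and V). If $C$ is not hyperelliptic, Martens' theorem gives
\begin{equation}\label{martens}
\dim W^r_d\leq d-2r-1,\qquad r\geq1,\quad d\leq g-1.
\end{equation}
For such a curve $W^1_{g-1}$ is non-empty of pure dimension $g-4$ if $g\geq4$, and connected if $g\geq5$. Consider the condition
\begin{itemize}
\item[(M)] $g\geq6$, and $C$ is not hyperelliptic, trigonal, bielliptic or a smooth plane quintic.
\end{itemize}
Every curve of gonality at least five satisfies it. Under (M), Mumford's theorem gives
\begin{equation}\label{mumford}
\dim W^1_d\leq d-4,\qquad d\leq g-2.
\end{equation}

Put $\Lambda=H^*(J)$. We write $\xi_C$ for the restriction of $\xi\in\Lambda^1$ to $C$, and $\eta\in H^2(C)$ for the class of a point. Choose a basis $\alpha_i,\beta_i$ $(1\leq i\leq g)$ of $\Lambda^1$ whose restrictions $a_i,b_i$ satisfy $a_ib_j=\delta_{ij}\eta$ and $a_ia_j=b_ib_j=0$. Set
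\[
\theta=\sum_i\alpha_i\beta_i,\qquad
\gamma=-\sum_i(\alpha_ib_i+a_i\beta_i)\in H^2(J\times C).
\]
Then $\theta$ is the class of $\Theta$. Let $x\in H^2(C_d)$ be the class of $o+C_{d-1}$. Pull backs of classes of $J$ are denoted by the same letters. The universal divisor $\{(D,p)\mid p\in D\}\subset C_d\times C$ has class
\begin{equation}\label{univ}
x+\gamma+d\eta .
\end{equation}
Indeed its pull back to $C^d\times C$ is a sum of $d$ diagonals. For $d\geq2$ one has $H^2(C_d)=\Lambda^2\oplus\Q x$ \cite{Ma}.

Define
\[
Z_d=C_d\times_JC_d=\{(D_1,D_2)\mid D_1\sim D_2\}.
\]
Let $R=\Lambda[x_1,x_2]$, where $x_1,x_2$ are variables of degree two. Sending $x_i$ to the pull back of $x$ by the $i$-th projection gives a homomorphism $\rho_d:R\to H^*(Z_d)$. We consider the graded ideals
\[
I_d=\Ker\rho_d\subset R,\qquad
K_d=\Ker\big(\Lambda\to H^*(W^1_d)\big)\subset\Lambda ,
\]
and put $I_d=R$ for $d<0$. Since $\theta$ is ample,
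\begin{equation}\label{dim}
\dim W^1_d\geq e\iff \theta^e\notin K_d\qquad(e\geq0).
\end{equation}

\begin{prop}\label{KI}
For $a\in\Lambda$ and $d\geq0$ we have $a\in K_d$ if and only if $(x_1-x_2)a\in I_d$.
\end{prop}

\pf The variety $Z_d$ is the union of the diagonal and the inverse image of $W^1_d$. These are subcomplexes of a triangulation of $Z_d$. The class $x_1-x_2$ vanishes on the first of them. If $a$ vanishes on the second, the product vanishes on the union.

Conversely suppose that $(x_1-x_2)a\in I_d$. Let $G^1_d$ be the variety of pencils of degree $d$, and $B$ the disjoint union of resolutions of its components. The members of the pencils form a $\PP^1$-bundle $\PP\to B$ with a map to $C_d$, and $x$ has degree one on the fibers. Hence $H^*(\PP\times_B\PP)$ is free over $H^*(B)$ with basis $1,x_1,x_2,x_1x_2$. Pulling back by $\PP\times_B\PP\to Z_d$ we see that $a$ vanishes on $B$. Now $J$ and $B$ are smooth and projective, and $B\to W^1_d$ is surjective. In this situation $H^*(J)\to H^*(B)$ and $H^*(J)\to H^*(W^1_d)$ have the same kernel (\cite{De}, Proposition 8.2.7). Thus $a\in K_d$. \qed

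\section{The operators $E$ and $F_d$}
Let $T^{\pm}$ be the $H^*(C)$-linear automorphisms of the graded commutative algebra $R\otimes H^*(C)$ given by
\[
T^\pm\xi=\xi\pm\xi_C\quad(\xi\in\Lambda^1),\qquad T^\pm x_i=x_i\pm\eta .
\]
They are inverse to each other. We write $\int_C$ for the coefficient of $\eta$. For $\phi\in R$ and $d\in\mathbb Z$ define
\begin{align}
E\phi&=\int_CT^+\phi,\nonumber\\
F_d\phi&=\int_C\big(x_1+\gamma+(d+1)\eta\big)\big(x_2+\gamma+(d+1)\eta\big)\,T^-\phi .\label{defF}
\end{align}
The operator $E$ lowers the degree by two and $F_d$ raises it by two.

\begin{prop}\label{stable}
We have $E(I_{d+1})\subset I_d$ and $F_d(I_d)\subset I_{d+1}$ for all $d$.
\end{prop}

\pf Since $Z_0$ is a point, $I_0$ contains all elements of positive degree. This settles the case $d<0$. For $d\geq0$ consider
\[
\sigma:Z_d\times C\to Z_{d+1}\times C,\qquad
(D_1,D_2,p)\mapsto(D_1+p,D_2+p,p).
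\]
For $\Phi\in R\otimes H^*(C)$ we have
\begin{equation}\label{sigma}
\sigma^*(\rho_{d+1}\otimes1)\Phi=(\rho_d\otimes1)T^+\Phi ,
\end{equation}
as one checks on generators. Take $\Phi=\phi\in I_{d+1}$. The coefficient of $\eta$ in (\ref{sigma}) gives $E\phi\in I_d$.

The map $\sigma$ is a homeomorphism onto the closed subvariety
\[
\Sigma=\{(D_1,D_2,p)\in Z_{d+1}\times C\mid p\in D_1,\ p\in D_2\}.
\]
Let $\phi\in I_d$. By (\ref{sigma}) the class of $T^-\phi$ vanishes on $\Sigma$, hence on an open neighborhood that retracts onto $\Sigma$. By (\ref{univ}) the product of the first two factors in (\ref{defF}) is the Euler class of the sum of the line bundles of the two universal divisors. This bundle has a section with no zero outside $\Sigma$, so its Euler class vanishes on the complement of $\Sigma$. The two open sets cover $Z_{d+1}\times C$. Therefore the integrand of (\ref{defF}) is zero in $H^*(Z_{d+1}\times C)$, and $F_d\phi\in I_{d+1}$. \qed

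Next we write these operators explicitly. Put
\[
e_1=x_1+x_2,\qquad e_2=x_1x_2,\qquad
\partial=\frac{\partial}{\partial x_1}+\frac{\partial}{\partial x_2},\qquad
\lambda=\sum_i\frac{\partial}{\partial\beta_i}\frac{\partial}{\partial\alpha_i}.
\]
Thus $\lambda$ is the contraction with the bivector inverse to $\theta$, normalized by $\lambda\theta=g$. Let $N$ act on $\Lambda^j[x_1,x_2]$ as multiplication by $j$.

\begin{lemma}\label{formula}
We have
\begin{gather}
E=\lambda+\partial,\qquad F_d=e_1(d+1-N)-2\theta+e_2(\lambda-\partial),\label{EF}\\
EF_d-F_{d-1}E=2(d+1-g).\label{sl2}
\end{gather}
\end{lemma}

\pf Let $\delta$ be the even $H^*(C)$-linear derivation of $R\otimes H^*(C)$ with $\delta\xi=\xi_C$ and $\delta x_i=0$. Then $T^\pm=\exp\big(\pm(\delta+\eta\partial)\big)$ and $\delta^2\phi=2\eta\lambda\phi$ for $\phi\in R$. Hence
\[
T^\pm\phi=\phi\pm\delta\phi+\eta(\lambda\pm\partial)\phi .
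\]
We have $\gamma a_i=\eta\alpha_i$ and $\gamma b_i=\eta\beta_i$. Since $\delta$ and $N$ are derivations, $\gamma\,\delta\phi=\eta N\phi$. As $\delta\theta=-\gamma$, this gives $\gamma^2=-2\eta\theta$. The product of the first two factors in (\ref{defF}) is therefore
\[
e_2+e_1\gamma+\big((d+1)e_1-2\theta\big)\eta ,
\]
and (\ref{EF}) follows.

Expanding $\delta^2(\theta\phi)$ we get $[\lambda,\theta]=g-N$. Also $[\lambda,N]=2\lambda$, $[\partial,e_1]=2$ and $[\partial,e_2]=e_1$. Thus
\begin{align*}
[E,F_d]&=-2e_1\lambda+2(d+1-N)-2(g-N)+e_1(\lambda-\partial)\\
&=2(d+1-g)-e_1E .
\end{align*}
Since $F_d-F_{d-1}=e_1$, this is (\ref{sl2}). \qed

\section{Existence of pencils}
For $a\in\Lambda$ and $0\leq d\leq g-1$ set
\[
\psi_d(a)=F_{g-2}F_{g-3}\cdots F_d\big((x_1-x_2)a\big)\in R,
\]
the product of operators being empty for $d=g-1$. By (\ref{EF}) it depends only on $a$, $d$ and the pair $(\Lambda,\theta)$.

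\begin{theorem}\label{criterion}
For every curve $C$ and $0\leq d\leq g-1$, a class $a\in\Lambda$ vanishes on $W^1_d$ if and only if $\psi_d(a)$ vanishes in $H^*(Z_{g-1})$.
\end{theorem}

\pf Put $V_d=R/I_d$. By Proposition \ref{stable} the operators induce maps $E:V_d\to V_{d-1}$ and $F:V_d\to V_{d+1}$. By (\ref{sl2}) their commutator acts on $V_d$ as the scalar $w_d=2(d+1-g)$. In view of Proposition \ref{KI} it suffices to show that $F$ is injective on $V_d$ for $d\leq g-2$.

Let $v\in V_d$ and $Fv=0$. The commutation relation gives
\[
FE^mv=-m(w_d-m+1)E^{m-1}v,\qquad m\geq1 .
\]
The coefficient is not zero because $w_d<0$. We have $E^mv=0$ for $m>d$. Descending induction on $m$ gives $v=0$. \qed

Together with (\ref{dim}) this yields

\begin{cor}\label{exist}
Let $0\leq d\leq g-1$ and $e\geq0$. Then $\dim W^1_d\geq e$ if and only if $\psi_d(\theta^e)\neq0$ in $H^*(Z_{g-1})$. In particular $C$ has gonality at most $d$ if and only if $\psi_d(1)\neq0$ in $H^{2g-2d}(Z_{g-1})$.
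\end{cor}

\section{Intersection complex}
In this section all curves are non-hyperelliptic. Write $X=C_{g-1}$, $Z=Z_{g-1}$, $u=u_{g-1}$, and let $p_1,p_2:Z\to X$ be the projections. For the Gysin map $u_*:H^*(X)\to\Lambda$, Poincar\'e's formula reads
\begin{equation}\label{poincare}
u_*(x^i)=\frac{\theta^{i+1}}{(i+1)!},\qquad i\geq0 .
\end{equation}

By (\ref{martens}) the map $X\to\Theta$ is a small resolution \cite{BB}. Hence
\[
\cP=Ru_*\Q_X
\]
is the intersection complex of $\Theta$, shifted so that it equals $\Q$ on the smooth locus (\cite{GM}, \S6.2). By proper base change and the K\"unneth formula,
\[
H^*(\Theta,\cP)=H^*(X),\qquad H^*(\Theta,\cP\otimes\cP)=H^*(Z),
\]
and the cup product of $y_1,y_2\in H^*(\Theta,\cP)$ is $p_1^*y_1\cdot p_2^*y_2$.

Let $C'$ be a second curve, whose objects are marked by a prime, and let $h:\Theta'\to\Theta$ be a homeomorphism. The genera are equal for reasons of dimension. By the Lefschetz theorem $H^1(\Theta,\mathbb Z)=H^1(J,\mathbb Z)$. So $h$ induces an isomorphism of algebras $h^*:\Lambda\to\Lambda'$ which preserves the integral lattices and is compatible with restriction to the theta divisors.

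The intersection complex is invariant under homeomorphisms (\cite{GM}, \S4). Choose an isomorphism $h^*\cP\simeq\cP'$, scaled so that it preserves $1\in H^0$. It induces isomorphisms
\[
h^*:H^*(X)\to H^*(X'),\qquad h^*:H^*(Z)\to H^*(Z').
\]
They are compatible with the actions of $H^*(\Theta)\simeq H^*(\Theta')$, and
\begin{equation}\label{cup}
h^*(p_1^*y_1\cdot p_2^*y_2)=p_1^*h^*y_1\cdot p_2^*h^*y_2 .
\end{equation}
Note that $h^*:H^*(X)\to H^*(X')$ need not be multiplicative.

\begin{lemma}\label{sign}
There is a sign $\nu=\pm1$ such that $u'_*h^*=\nu\,h^*u_*$ and $h^*\theta=\nu\theta'$.
\end{lemma}

\pf The Gysin map is defined by $\int_Ja\cdot u_*y=\int_Xa\,y$ for $a\in\Lambda$. The map $h^*$ preserves $\int_J$ up to sign. It also preserves $\int_X$ up to sign, because $H^{2g-2}(\Theta,\mathbb Z)=H^{2g-2}(X,\mathbb Z)=\mathbb Z$. This gives the first identity. The second is obtained by applying it to $1$. \qed

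\section{The class $x$}
Let $\iota$ be the involution $L\mapsto K_C\otimes L^{-1}$ of $\Theta$. It acts on $\Lambda$ as $(-1)^N$. The purpose of this section is to prove

\begin{prop}\label{rigid}
Suppose that $C$ is non-hyperelliptic and that $C'$ satisfies {\rm(M)}. Let $h:\Theta'\to\Theta$ be a homeomorphism. After replacing $h$ by $h\circ\iota'$ if necessary, we have $h^*(x^i)=(\nu x')^i$ for all $i\geq0$.
\end{prop}

We need three lemmas, in which the curve is assumed to satisfy (M). The first is proved in Appendix A.

\begin{lemma}\label{hom}
In the derived category of sheaves on $\Theta$,
\[
\dim\Hom(\cP,\cP[2])\leq\dim H^2(X)+1 .
\]
\end{lemma}

\begin{lemma}\label{moments}
Let $t$ be the operator on $H^*(X)$ induced by a morphism $\cP\to\cP[2]$. Suppose that
\[
u_*\big(t^i(1)\big)=\frac{\theta^{i+1}}{(i+1)!},\qquad i=1,2,3 .
\]
Then $t(1)$ is $x$ or $\theta-x$. In the first case $t$ is multiplication by $x$.
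\end{lemma}

\pf Let $Y$ be a component of $W^1_{g-1}$. By (\ref{martens}) its general point is a complete pencil. Let $B$ be a resolution of the closure of the set of these pencils in $G^1_{g-1}$. Let $\pi:\PP\to B$ be the $\PP^1$-bundle of their members and $j:\PP\to X$ the natural map. Since $\dim\PP=\dim X-2$, the operator
\[
\tau=j_*\pi^*\pi_*j^*
\]
has degree two. The maps $j$ and $\pi$ are proper maps of smooth varieties over $\Theta$, so $\tau$ is induced by a morphism $\cP\to\cP[2]$. From $\pi_*1=0$ and $\pi_*j^*x=1$ we get
\begin{equation}\label{tau}
\tau(1)=0,\qquad u_*\tau=0,\qquad u_*\big(x\,\tau(x)\big)=[Y]\neq0 .
\end{equation}
In particular $\tau$ is not multiplication by a class. Multiplication by any $y\in H^2(X)$ is also induced by a morphism $\cP\to\cP[2]$. Lemma \ref{hom} now shows that
\[
t=y+c\,\tau,\qquad y\in H^2(X),\quad c\in\Q .
\]

Put $z=x-\theta/2$. By (\ref{poincare}), $u_*z=0$ and $u_*z^2=-\theta^3/12$. Write $y=a+bz$ with $a\in\Lambda^2$ and $b\in\Q$. The condition for $i=1$ is $a\theta=\theta^2/2$, so $a=\theta/2$ by the hard Lefschetz theorem. By (\ref{tau}) the condition for $i=2$ is
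\[
\frac{\theta^3}{6}=u_*y^2=\frac{\theta^3}{4}-\frac{b^2\theta^3}{12}.
\]
Thus $b=\pm1$, and $t(1)=y$ is $x$ or $\theta-x$. If $y=x$, then $t^2(1)=x^2+c\,\tau(x)$ and
\[
u_*\big(t^3(1)\big)=\frac{\theta^4}{24}+c\,[Y].
\]
The condition for $i=3$ gives $c=0$. \qed

\begin{lemma}\label{iota}
$\iota^*x=\theta-x$.
\end{lemma}

\pf The sign of Lemma \ref{sign} is $+1$ for $\iota$. By (\ref{poincare}) the operator $\iota^*\circ x\circ(\iota^*)^{-1}$ satisfies the hypothesis of Lemma \ref{moments}. So it is enough to exclude $\iota^*x=x$.

Let $X^0=X-u^{-1}(W^1_{g-1})$, which we identify with the smooth locus of $\Theta$. Over it $\cP=\Q$, and $\iota^*$ is the usual pull back. At a point $D\in X^0$ the differential of the theta function is a non-zero holomorphic one form on $C$ with divisor $D+\iota(D)$ (\cite{ACGH}, Chapter VI). Differentiate the theta function in the direction tangent to $u_1(C)$ at $u_1(o)$. The result is a section of $\mathcal O_\Theta(\Theta)$, which vanishes at $D\in X^0$ exactly when $o\in D$ or $o\in\iota(D)$. These two loci are irreducible divisors of classes $x$ and $\iota^*x$. Hence $\theta$ is a linear combination of $x$ and $\iota^*x$ on $X^0$. The same holds on $X$, since $X-X^0$ has codimension at least two. As $\theta$ is not a multiple of $x$, we have $\iota^*x\neq x$. \qed

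\noindent{\it Proof of Proposition \ref{rigid}.}
Consider the operator $t=\nu\,h^*\circ x\circ(h^*)^{-1}$ on $H^*(X')$. It is induced by a morphism $\cP'\to\cP'[2]$, and $t^i(1)=\nu^ih^*(x^i)$. By Lemma \ref{sign} and (\ref{poincare}),
\[
u'_*\big(t^i(1)\big)=\nu^{i+1}\frac{(h^*\theta)^{i+1}}{(i+1)!}=\frac{\theta'^{\,i+1}}{(i+1)!}.
\]
Thus Lemma \ref{moments} applies to $C'$ and $t$. If $t(1)=\theta'-x'$, replace $h$ by $h\circ\iota'$. This does not change $\nu$, and by Lemma \ref{iota} we then have $t(1)=x'$. So $t$ is multiplication by $x'$, and $\nu^ih^*(x^i)=x'^{\,i}$. \qed

\section{Topological invariance of gonality}
For curves not satisfying (M) we need one more lemma, which is proved in Appendix B.

\begin{lemma}\label{trigonal}
Let $C$ and $C'$ be non-hyperelliptic curves of genus $g\geq5$ with homeomorphic theta divisors. If $C$ is trigonal, so is $C'$.
\end{lemma}

\begin{theorem}\label{main}
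Let $C$ and $C'$ be compact Riemann surfaces of genus at least two, and let $h:\Theta'\to\Theta$ be a homeomorphism of their theta divisors.

\noindent{\rm(i)} For every $d$ the varieties $W^1_d(C)$ and $W^1_d(C')$ are both empty or have the same dimension. In particular $C$ and $C'$ have the same gonality.

\noindent{\rm(ii)} If one of the curves satisfies {\rm(M)}, then $h^*K_d=K'_d$ for $0\leq d\leq g-1$. That is, the same cohomology classes of the Jacobian vanish on $W^1_d$ for the two curves.
\end{theorem}

\pf For $d\geq g$ the dimension of $W^1_d$ depends only on $g$ and $d$, by the Riemann--Roch theorem. So we may assume $d\leq g-1$ and $g\geq3$. The second intersection cohomology group of $\Theta$ has dimension $\binom{2g}{2}$ for a hyperelliptic curve \cite{BB,N}. For any other curve it equals $H^2(X)$ and has dimension $\binom{2g}{2}+1$. Thus if one curve is hyperelliptic, both are, and $W^1_d$ is a translate of $W_{d-2}$ for both. From now on neither is hyperelliptic.

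Suppose that one of the curves satisfies (M). By symmetry let it be $C'$. Since $\iota'$ preserves graded ideals of $\Lambda'$, we may normalize $h$ as in Proposition \ref{rigid}. Extend $h^*:\Lambda\to\Lambda'$ to an isomorphism of algebras $H:R\to R'$ by $H(x_i)=\nu x_i$. By Proposition \ref{rigid} and (\ref{cup}) we have $h^*\rho_{g-1}=\rho'_{g-1}H$. Hence
\[
H(I_{g-1})=I'_{g-1}.
\]
Conjugation by $H$ takes $\theta,\lambda,e_1,\partial$ to $\nu$ times the corresponding operators on $R'$, and it preserves $e_2$ and $N$. By (\ref{EF}) we get $HF_d=\nu F'_dH$. Consequently
\[
H\psi_d(a)=\nu^{g-d}\,\psi'_d(h^*a),\qquad a\in\Lambda .
\]
Theorem \ref{criterion} now gives (ii). Then (i) follows from (\ref{dim}) and $h^*\theta=\pm\theta'$.

Suppose finally that neither curve satisfies (M). For both of them $W^1_d$ is empty if $d\leq2$, and $W^1_3$ is finite and non-empty if $g=4$. This settles $g\leq4$. If $g\geq5$, each curve has genus five or is trigonal, bielliptic or a plane quintic. In all these cases $\dim W^1_4\geq1$. Adding base points and using (\ref{martens}) we find $\dim W^1_d=d-3$ for $4\leq d\leq g-1$. The set $W^1_3$ is finite by (\ref{martens}). By Lemma \ref{trigonal} it is empty for both curves or for neither. \qed

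Two known theorems give further consequences. Let $C$ have genus $g\geq4$ and gonality $k$. By \cite{CM} its Clifford index is $k-2$ or $k-3$, and it is $k-2$ if $W^1_k$ is finite. Aprodu \cite{Ap} proved Green's conjecture on canonical syzygies for the curves with $3\leq k\leq g/2+1$ that satisfy the linear growth condition
\[
\dim W^1_{k+n}\leq n,\qquad 0\leq n\leq g-2k+2 .
\]

\begin{cor}
The linear growth condition depends only on the topological type of $\Theta$. The Clifford indices of two curves of genus $g\geq4$ with homeomorphic theta divisors differ by at most one. They are equal if one of the curves has finitely many pencils of minimal degree.
\end{cor}

\section{Examples}
In the following the curves are non-hyperelliptic.

\medskip
\noindent{\bf Example} Genus three.

Here $\Theta=X$ is smooth. The residue identifies the cokernel of $H^3(J)\to H^3(J-\Theta)$ with the kernel of $u_*$ on $H^2(X)$. By (\ref{poincare}) this kernel is spanned by $z=x-\theta/2$. In \cite{CN} the same cokernel accounts for the one generator of $A$ that is needed besides $1$ and the minors of the Hessian of the logarithm of the theta function. Proposition \ref{rigid} concerns the counterpart of this class in higher genus.

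\medskip
\noindent{\bf Example} Genus five.

Put $f(x)=6x^2-3\theta x+\theta^2/2$. By (\ref{EF}),
\[
\psi_3(1)=(x_1-x_2)(4e_1-2\theta)=\tfrac23\big(f(x_1)-f(x_2)\big).
\]
A class on $X$ comes from $H^*(\Theta)$ if and only if its two pull backs to $Z$ agree (\cite{De}, Proposition 8.2.5). So $f(x)$ comes from $H^4(\Theta)$ if and only if $C$ is not trigonal.

By (\ref{poincare}) we have $u_*f(x)=0$ and $\int_Xf(x)^2=6$. If $C$ is not trigonal, the Poincar\'e dual of $f(x)$ therefore has non-zero image in $H_4(\Theta)$ and zero image in $H_4(J)$. It is the residue of an element of
\[
H^5(J-\Theta,\mathbb C)\simeq A\Big/\sum_{i=1}^5\partial_iA
\]
which does not come from $H^5(J,\mathbb C)$. Here the $\partial_i$ are a basis of the invariant vector fields.

\medskip
\noindent{\bf Example} Genus seven.

The generic curve has gonality five. Formula (\ref{EF}) gives
\[
\psi_4(1)=2(x_1-x_2)(15e_1^2-12e_2-9\theta e_1+2\theta^2).
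\]
By Corollary \ref{exist} this class is zero in $H^6(Z)$ exactly for the curves of gonality five.

\appendix
\section{Proof of Lemma \ref{hom}}
Let $r\geq2$ and suppose that $W^r_{g-1}$ is not empty. Subtracting $r-1$ variable points maps it into $W^1_{g-r}$. Each subtraction raises the dimension by one, since $C$ generates $J$. By (\ref{mumford}) we get
\begin{equation}\label{higher}
\dim W^r_{g-1}+2r\leq g-3,\qquad r\geq2 .
\end{equation}

Next we show that $W^1_{g-1}$ is irreducible. This is contained in \cite{T}, and we include the short argument. The scheme $W^1_{g-1}$ is connected. It is determinantal of the expected dimension $g-4$, hence Cohen--Macaulay. By Serre's criterion it is normal, and so irreducible, provided that its singular locus has dimension at most $g-6$.

By (\ref{higher}) we need only consider points $L$ with $h^0(L)=2$. Write $L=M(D)$, where $D$ is the base divisor, and put $m=\deg D$. The point $L$ is singular if and only if the Petri map
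\[
H^0(L)\otimes H^0(K_C\otimes L^{-1})\to H^0(K_C)
\]
is not injective. By the base point free pencil trick its kernel is $H^0(K_C\otimes M^{-2}(-D))$. Suppose that this is not zero. If $m=0$, then $L$ is one of the finitely many theta characteristics. If $m\geq1$, then $M$ moves in dimension at most $g-5-m$ by (\ref{mumford}). The divisor $D$ is a part of a member of $|K_C\otimes M^{-2}|$. This is a special linear system of degree $2m$ with $0<2m<2g-2$. Since $C$ is not hyperelliptic, it has dimension at most $m-1$ by Clifford's theorem. Thus $L$ moves in dimension at most $g-6$, as required.

Let $\Delta\simeq X$ be the diagonal of $Z$. The fiber of $Z$ over a point with $h^0=r+1$ is $\PP^r\times\PP^r$. By (\ref{higher}) and the irreducibility just proved, $Z-\Delta$ has dimension $g-2$ and exactly one component of this dimension. The exact sequence
\[
H_{2g-4}(\Delta)\to H_{2g-4}(Z)\to H^{BM}_{2g-4}(Z-\Delta)=\Q
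\]
of Borel--Moore homology gives $\dim H_{2g-4}(Z)\leq\dim H^2(X)+1$. Finally, since $X$ is smooth of dimension $g-1$ and $u$ is proper, base change and Verdier duality give
\[
\Hom(\cP,\cP[k])\simeq H_{2g-2-k}(Z)
\]
(\cite{CG}, \S8.6). The case $k=2$ proves the lemma. \qed

\section{Proof of Lemma \ref{trigonal}}
Let $h:\Theta'\to\Theta$ be a homeomorphism. The set $W^1_{g-1}$ is the support of the second cohomology sheaf of $\cP$. Hence $h$ maps $W^1_{g-1}(C')$ onto $W^1_{g-1}(C)$.

These varieties have pure dimension $g-4$. Their top integral homology is free on the classes of the irreducible components. For a top class, take the closure of the set of points at which its image in local homology is non-zero. This is the union of the components occurring in the class. So the classes of the components are characterized topologically, up to sign, as the indivisible classes for which this set is minimal.

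Adding $g-4$ points to the pencil of degree three on $C$ gives a component $Y$ of $W^1_{g-1}(C)$. It is a translate of $W_{g-4}$ and has class $\theta^4/4!$. By the above there is a component $Y'$ of $W^1_{g-1}(C')$ with $h_*[Y']=\pm[Y]$. By Lemma \ref{sign} its class in $J'$ is $\pm\theta'^{\,4}/4!$, and the sign is positive since $Y'$ is effective.

Debarre proved that an effective cycle of class $\theta^k/k!$ in a Jacobian is a translate of $W_{g-k}$ or of $-W_{g-k}$ (\cite{Db}, Theorem 5.1). Replacing $Y'$ by $\iota'(Y')$ if necessary, we obtain a line bundle $M$ of degree three on $C'$ with $h^0(M(D))\geq2$ for every effective divisor $D$ of degree $g-4$. By the Riemann--Roch theorem $h^0(K_{C'}\otimes M^{-1}(-D))\geq2$. Taking $D$ general we get $h^0(K_{C'}\otimes M^{-1})\geq g-2$, that is, $h^0(M)\geq2$. Thus $C'$ is trigonal. \qed

\begin{thebibliography}{ACGH}
\bibitem[Ap]{Ap} M. Aprodu, Remarks on syzygies of $d$-gonal curves, Math. Res. Lett. 12 (2005), 387--400.
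\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, Geometry of Algebraic Curves I, Springer, 1985.
\bibitem[BB]{BB} P. Bressler and J.-L. Brylinski, On the singularities of theta divisors on Jacobians, J. Algebraic Geom. 7 (1998), 781--796.
\bibitem[B]{B} N. Budur, Local structure of theta divisors and related loci of generic curves, J. Singul. 28 (2025), 181--196.
\bibitem[CN]{CN} K. Cho and A. Nakayashiki, Differential structure of Abelian functions, Internat. J. Math. 19 (2008), 145--171.
\bibitem[CG]{CG} N. Chriss and V. Ginzburg, Representation Theory and Complex Geometry, Birkh\"auser, 1997.
\bibitem[CM]{CM} M. Coppens and G. Martens, Secant spaces and Clifford's theorem, Compositio Math. 78 (1991), 193--212.
\bibitem[Db]{Db} O. Debarre, Minimal cohomology classes and Jacobians, J. Algebraic Geom. 4 (1995), 321--335.
\bibitem[De]{De} P. Deligne, Th\'eorie de Hodge III, Publ. Math. IH\'ES 44 (1974), 5--77.
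\bibitem[FK]{FK} M. Finkelberg and A. Kuznetsov, Global intersection cohomology of quasimaps' spaces, Internat. Math. Res. Notices (1997), 301--328.
\bibitem[GM]{GM} M. Goresky and R. MacPherson, Intersection homology II, Invent. Math. 72 (1983), 77--129.
\bibitem[Ma]{Ma} I. G. Macdonald, Symmetric products of an algebraic curve, Topology 1 (1962), 319--343.
\bibitem[MN]{MN} A. Marian and A. Negu\c{t}, The cohomology of the Quot scheme on a smooth curve as a Yangian representation, arXiv:2307.13671.
\bibitem[Nj]{Nj} H. Nakajima, Heisenberg algebra and Hilbert schemes of points on projective surfaces, Ann. of Math. 145 (1997), 379--388.
\bibitem[N]{N} A. Nakayashiki, On the cohomology of theta divisors of hyperelliptic Jacobians, arXiv:math/0010006.
\bibitem[T]{T} M. Teixidor i Bigas, For which Jacobi varieties is Sing $\Theta$ reducible?, J. Reine Angew. Math. 354 (1984), 141--149.
\bibitem[V]{V} J.-L. Verdier, Stratifications de Whitney et th\'eor\`eme de Bertini--Sard, Invent. Math. 36 (1976), 295--312.
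\bibitem[W]{W} R. Weissauer, Brill--Noether sheaves, arXiv:math/0610923.
\end{thebibliography}

\end{document}
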